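\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bOp}{\mathbf{Op}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ch}{\operatorname{Ch}}
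\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Lb}{\bar\Lambda}
\newcommand{\Lt}{\tilde\Lambda}

\title{Hyperbolic ordinariness in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $(g,r)$ with $3g-3+r\geq 2$. We prove that, for all sufficiently large primes $p$, every smooth $r$-pointed curve of genus $g$ in characteristic $p$ carries an ordinary nilpotent indigenous bundle. For such $p$ this answers a question of Mochizuki, and removes the genericity hypothesis from his $p$-adic uniformization theorem. In genus zero it says that Dwork's accessory parameter equations have a simple solution for every position of the singularities.\\[2ex]
2020 Mathematics Subject Classification: Primary 14H10, 14G17; Secondary 14D20, 12H20
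\end{abstract}

Let $X$ be a smooth projective curve of genus $g$ with $r$ marked points, over an algebraically closed field of characteristic $p>2$, and put $n=3g-3+r$. The indigenous bundles on $X$ form an affine space of dimension $n$. In genus zero they are the second order Fuchsian operators with logarithmic local monodromy, and the coordinates on this space are the accessory parameters. Nilpotence of the $p$-curvature imposes $n$ equations, which have $p^n$ solutions counted with multiplicity (Dwork \cite{Dwork}, Mochizuki \cite{M1}). A solution of multiplicity one is called {\sl ordinary}, and $X$ is {\sl hyperbolically ordinary} if such a solution exists.

Ordinary solutions are the input of $p$-adic Teichm\"uller theory. Each one determines a canonical lift of $X$ to the Witt vectors and a $p$-adic analog of the Fuchsian uniformization (\cite{M1}; see \cite{LSYZ} for a second approach). Mochizuki proved that the general curve is hyperbolically ordinary. Among the basic open questions of his theory he asks whether {\sl every} curve is (\cite[Introduction, \S 2.1]{M2}). The corresponding statement for abelian varieties is false in every characteristic.

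Little has been known about special curves. Bouw and Wewers study the type $(0,4)$ in \cite[\S 6]{BW}. Hoshi \cite{Hoshi} treats hyperelliptic curves of genus at most $5$ for $p=3$. Bouw \cite{Bouw} determines which strata of the space of nilpotent solutions in genus zero are nonempty, letting the singularities move. To our knowledge, there was no type with $n\geq 2$ for which the answer was known for infinitely many $p$. We settle all these types for all but finitely many $p$.

\bigskip\noindent{\bf Theorem \ref{mainthm}} {\sl Fix $(g,r)$ with $n\geq 2$ and an integer $d\geq 0$. There is a constant $p_0=p_0(g,r,d)$ such that every smooth $r$-pointed curve of genus $g$ in characteristic $p\geq p_0$ is hyperbolically ordinary. Moreover, its ordinary nilpotent indigenous bundles do not all lie on a hypersurface of degree $\leq d$.}

\bigskip\noindent
In particular, a curve of such a type over a number field has hyperbolically ordinary reduction at all but finitely many primes. The proof gives no explicit value of $p_0$, and the question remains open for the primes below $p_0$.

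\bigskip\noindent
Here is an outline of the argument. It takes place on the moduli space $S$ of all rank two connections on $X$, which has dimension $2n$ and contains the affine space $\Op$ of indigenous bundles. In characteristic $p$ the connections with nilpotent $p$-curvature form a projective variety, with a distinguished component $\Lb$ of dimension $n$. Let $J$ be the Jacobian determinant of the $n$ equations on $\Op$. We show that $J$ is nonzero at some point of $\Op\cap\Lb$.

To this end we consider the coherent cohomology in degree $n$ of a natural sheaf on $S$, twisted by the universal bundle at $m$ variable points of $X$. It is a module over the differential operators on $X^m$. Integration over $\Lb$ is a nonzero functional on it. On a class supported on $\Op$, its value is a linear combination of the values of $J$ on $\Op\cap\Lb$ (Proposition \ref{resprop}). It therefore suffices to show that the classes supported on $\Op$ generate enough of the cohomology. This no longer involves $p$, and we prove it in characteristic zero, for every curve (Theorem \ref{genthm}). There we degenerate $S$ to the Hitchin fibration. Smooth spectral curves are handled by the monodromy of their Prym varieties, and singular ones by a count of dimensions.

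Several ideas are borrowed. Turning sheaves on a moduli space of connections into $\cD$-modules is the basic construction of the geometric Langlands program (\cite{Laumon}, \cite{Arinkin1}), although we use no result from that program. The formal splitting in \S\ref{smoothsec} is the WKB method, in the form found in \cite{Arinkin2}. Deducing the nonvanishing of a Hasse invariant from generation under a connection goes back to Igusa; see Ogus \cite{Ogus}.

\section{Connections and their moduli}\label{modsec}
This section fixes notation and collects the facts on moduli spaces that we need. Throughout, $n=3g-3+r\geq 2$ and the characteristic is not $2$.

\subsection{Ordinary indigenous bundles}\label{indisec}
Let $D=x_1+\dots+x_r$ be the divisor of marked points. Put
\[
\omega=\Omega_X(D),\qquad B=H^0(X,\omega^2(-D))\subset H^0(X,\omega^2),
\]
so that $\dim B=n$. Fix a line bundle $\vartheta$ with $\vartheta^2\simeq\Omega_X$.

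\begin{defn}\label{conndef}
Let $\hbar$ be a scalar. An {\sl $\hbar$-connection} is a rank two bundle $E$ with $\det E\simeq\OO(-D)$, together with a map $\nabla:E\to E\otimes\omega$ such that
\begin{itemize}
\item[(a)] $\nabla(ae)=\hbar\, e\otimes da+a\nabla e$, and $\nabla$ induces $\hbar\, d$ on $\OO(-D)$;
\item[(b)] $\Res_{x_i}\nabla-\hbar/2$ is nilpotent for every $i$.
\end{itemize}
It is an {\sl oper} if $\vartheta$ is a subbundle of $E$ and $\nabla$ induces an isomorphism $\vartheta\to(E/\vartheta)\otimes\omega$.
\end{defn}

For $\hbar=0$ these objects are Higgs bundles, and we write $\theta$ for $\nabla$. For $\hbar=1$ the opers form an affine space $\Op$ under $B$. Their projectivizations are the indigenous bundles of \cite{M1}.

Suppose that the characteristic is $p>0$. A prime denotes the Frobenius twist, and $F:X\to X'$ is the relative Frobenius morphism. The determinant of the $p$-curvature $\psi$ of an $\hbar$-connection descends to an element
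\[
V=(V_1,\dots,V_n)\in B'.
\]
We write $J$ for the Jacobian determinant of $V:\Op\to B'$.

\begin{defn}
A point $z\in\Op$ is {\sl nilpotent} if $V(z)=0$. A nilpotent point is {\sl ordinary} if $J(z)\neq0$.
\end{defn}

Mochizuki defines ordinariness by the bijectivity of a Frobenius map on $H^1(X,\omega^{-1})$, and shows that this map is dual to $dV$ (\cite[Chapter II, \S\S 2--3]{M1}). The two definitions therefore agree. The ordinary nilpotent points form the \'etale locus $\mathcal N^{\rm ord}_{g,r}$ of the finite flat morphism $\mathcal N_{g,r}\to\mathcal M_{g,r}$, where $\mathcal N_{g,r}$ is the stack of curves with a nilpotent indigenous bundle.

\subsection{The Hodge moduli space}\label{hodgesec}
Let $\bM\to\A^1$ be the coarse moduli space of semistable $\hbar$-connections, with $\hbar$ as coordinate on $\A^1$. It is quasi-projective, and also exists for a family of curves (\cite{Simpson1}, \cite{Nitsure}, \cite{Langer1}). The group $\Gm$ acts by scaling $\nabla$ and $\hbar$. We use the following standard facts.

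\begin{itemize}
\item[(M1)] There is a $\Gm$-linearized ample line bundle $\cA$ on $\bM$. Its degree on a family $E$ parameterized by a complete curve is a fixed positive multiple of $c_2(\End E)$.

\item[(M2)] Every $\Gm$-orbit has a limit at $0$. The Hitchin map $h=-\det\theta:\bM_0\to B$ on the fiber $\hbar=0$ is proper, and its fibers have dimension $\leq n$. Let $B^\circ\subset B$ be the set of $q$ which have only simple zeros as sections of $\omega^2$. For $q\in B^\circ$ the spectral curve $\Sigma_q:\xi^2=q$ is smooth, and $h^{-1}(q)$ parameterizes line bundles on $\Sigma_q$ with fixed norm. Over $B^\circ$ the map $h$ is the abelian scheme of Prym varieties (\cite{BNR}).

\item[(M3)] Let $\bU\subset\bM$ be the open set of stable objects with $\Res_{x_i}\nabla\neq\hbar/2$ for all $i$. It is smooth over $\A^1$ of relative dimension $2n$. The relative tangent space is the first hypercohomology of the parabolic de Rham complex of $\End^0E$, and it carries a symplectic form (cf.\ \cite{Inaba}). The set $\bU$ contains $h^{-1}(B^\circ)$ and the locus $\bOp$ of opers. The fibers of $h$ over $B^\circ$ and of $\bOp\to\A^1$ are Lagrangian.

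\item[(M4)] In characteristic $p$ the map $(V,\hbar):\bM\to B'\times\A^1$ is proper (\cite{Langer1}, \cite[\S 5]{Langer2}). The functions $V_i$ have weight $2p$, and on $\bM_0$ the map $V$ is $h$ followed by Frobenius, up to sign.
\end{itemize}

In rank two the dimension bound in (M2) is a short count. A nonzero nilpotent Higgs field with kernel $L$ is given by an effective divisor of $M\otimes\omega$ and a class in $H^1(M)$, where $M=L\otimes(E/L)^{-1}$. It thus depends on $\deg(M\otimes\omega)-\chi(M)=n$ parameters. The other fibers are bounded by semicontinuity.

A semistable object is an oper if and only if $H^0(E\otimes\vartheta^{-1})\neq0$, so $\bOp$ is closed in $\bM$. It is an affine space with coordinates $b_1,\dots,b_n$ of weight $2$ and $\hbar$ of weight $1$. Its fiber at $\hbar=0$ is the Hitchin section of $h$.

For the rest of this section and in \S\ref{gensec}, the ground field is an algebraically closed subfield $K$ of $\mathbb C$. The variety $\bU$ is irreducible. Indeed, by (M2) the closure of any component meets $\hbar=0$ in a set of dimension $2n$. It therefore contains the irreducible set $h^{-1}(B^\circ)$, along which $\bM$ is smooth.

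Let $\bS$ be the normalization of the closure of $\bU$. Write $\bS_0$ and $S$ for its fibers at $\hbar=0$ and $\hbar=1$. We use the letters $h$ and $\cA$ also for their pullbacks to $\bS_0$ and $\bS$.

\subsection{A compactification}\label{compsec}
Put $\bS^*=\bS\setminus h^{-1}(0)$ and $\bS_0^*=\bS_0\cap\bS^*$. By (M2) and Simpson's compactification theorem, the quotient $\bar S=\bS^*/\Gm$ is a proper variety (\cite[\S 11]{Simpson2}, \cite[Compactification Theorem II]{dCZ}). All stabilizers lie in $\{\pm1\}$. Hence $\hbar^2=0$ defines a Cartier divisor $\Delta$ on $\bar S$, with complement $S$.

Let $\cF$ be an equivariant coherent sheaf on $\bS$ without $\hbar$-torsion, and put $\cF_0=\cF/\hbar\cF$. A subscript $j$ denotes the part of weight $j$. The spaces $H^i(\bS^*,\cF)_j$ are finite dimensional, and their direct limit under multiplication by $\hbar$ is $H^i(S,\cF|_S)$. There is an exact sequence
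\begin{equation}\label{leseq}
H^i(\bS^*,\cF)_{j-1}\xrightarrow{\hbar}H^i(\bS^*,\cF)_j\to H^i(\bS_0^*,\cF_0)_j\to H^{i+1}(\bS^*,\cF)_{j-1}\xrightarrow{\hbar}\cdots.
\end{equation}
Local cohomology at the origin of $B$ vanishes in large weights, so
\begin{equation}\label{largeeq}
H^i(\bS_0^*,\cF_0)_j=H^0(B,R^ih_*\cF_0)_j\qquad\text{for }j\gg0.
\end{equation}
The same formulas hold with parameters.

\begin{lem}\label{amplelem}
After replacing $\cA$ by a power, the following hold.
\begin{itemize}
\item[(a)] There is a $c>0$ with $\dim H^0(\bS^*,\cA)_j\geq cj^n$ for all $j\gg0$.
\item[(b)] There is an ample line bundle $\Theta$ on $\bar S$ such that $\Theta|_S=\cA$ and $\Theta(-\Delta)$ is ample.
\end{itemize}
\end{lem}

\begin{proof}
Take an even power such that $\cA$ is very ample and $R^1h_*(\cA|_{\bS_0})=0$. By (\ref{leseq}) and (\ref{largeeq}), multiplication by $\hbar$ on the spaces $H^1(\bS^*,\cA)_j$ is eventually surjective, hence eventually bijective. Therefore $H^0(\bS^*,\cA)_j\to H^0(\bS_0^*,\cA)_j$ is surjective for $j\gg0$. Since $h_*(\cA|_{\bS_0})$ has positive rank on $B$, summing over $j$ gives (a).

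For even $j$, let $\cA_j$ be the line bundle on $\bar S$ whose sections are the weight $j$ sections of $\cA$. For $j\gg0$ it is ample and globally generated on the boundary, which is projective over $\PP(B)$. We have just seen that these boundary sections lift to $\bar S$. For $j\gg0$ the sections of $\cA_j$ also embed $S$. So $\cA_j$ is globally generated and contracts no curve, and is therefore ample. Take $\Theta=\cA_{j+2}$.
\end{proof}

\section{A generation theorem in characteristic zero}\label{gensec}
In \S\ref{ddefsec} and \S\ref{gysinsec} we attach $\cD$-modules to sheaves on $\bS$ and state Theorem \ref{genthm}. The remaining subsections contain its proof. The curve $X$ is arbitrary.

\subsection{Definitions}\label{ddefsec}
Fix an even integer $m\geq 2n+2$ and put $Y=X^m$. Let $\cD$ be the sheaf of logarithmic differential operators on $Y$ with respect to the divisors $y_i\in D$, and let $\cR$ be its Rees algebra, with parameter $\hbar$. Then $\cR/\hbar=\gr\cD$ is the algebra of functions on the total space $T$ of $\bigoplus_i\pr_i^*\omega$. We write $(y_i,\xi_i)$ for the points of $T$ and define
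\[
Z=\{(q,y,\xi)\in B\times T\mid \xi_i^2=q(y_i)\text{ for all }i\}.
\]
The map $Z\to B$ is proper, with fibers $\Sigma_q^m$.

Let $Y^\circ\subset Y$ be the open set of $y$ such that no nonzero $q\in B$, viewed as a section of $\omega^2$, vanishes at all $y_i$. Its complement has dimension $\leq n-1$. Let $Z^\circ$ be the preimage of $Y^\circ$ in $Z$. Then
\begin{equation}\label{badeq}
\dim(Z\setminus Z^\circ)\leq 2n-1\leq m-2.
\end{equation}
Over $Y^\circ$ one recovers $q$ linearly from the $\xi_i^2$, so $Z^\circ$ is a closed subscheme of $T|_{Y^\circ}$.

On the moduli stack, the universal bundle defines a bundle with fibers $E_{y_1}\otimes\dots\otimes E_{y_m}$. Take its direct image on $\bM\times Y$, and let $\cP$ be the pullback to $\bS\times Y$. Since $m$ is even, $\cP$ is the evident vector bundle over $\bU\times Y$. The universal $\hbar$-connection makes $\cP$ a graded $\cR$-module, on which $\cR$ acts $\OO_\bS$-linearly. On $\cP/\hbar\cP$ we have $\xi_i^2=h(y_i)$, by the Cayley--Hamilton theorem.

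For an equivariant coherent sheaf $\cG$ on $\bS$, let $\cF$ be the quotient of $\cG\otimes\cP$ by its $\hbar$-torsion. Writing $\pr$ for the projection to $Y^\circ$, we put
\[
\Phi(\cG)=\bigoplus_{j\geq0}R^n\pr_*(\cF|_{\bS^*\times Y^\circ})_j,\qquad
M(\cG)=R^n\pr_*\big((\cG\otimes\cP)|_{S\times Y^\circ}\big).
\]
Thus $\Phi(\cG)$ is a graded $\cR$-module, and $M(\cG)=\Phi(\cG)/(\hbar-1)$ is a $\cD$-module, filtered by the images of the $\Phi(\cG)_j$.

\begin{lem}\label{goodlem}
The $\cD$-module $M(\cG)$ is coherent and its filtration is good. The sheaf $\gr M(\cG)$ is an $\OO_{Z^\circ}$-module. In large degrees it is a subquotient of $R^nh_*\cF_0$.
\end{lem}

\begin{proof}
Each $\Phi(\cG)_j$ is $\OO_{Y^\circ}$-coherent, because $\bar S$ is proper. By (\ref{leseq}), the map from $\Phi(\cG)/\hbar$ to $R^n\pr_*(\cF_0|_{\bS_0^*\times Y^\circ})$ is injective in positive degrees. The ideal of $Z^\circ$ is generated in degree two and kills the target, so it kills $\Phi(\cG)/\hbar$. By (\ref{largeeq}), the target agrees in large degrees with $R^nh_*\cF_0$. This is a coherent sheaf on $Z^\circ$, hence on $T|_{Y^\circ}$. So $\Phi(\cG)/\hbar$ is coherent over $\gr\cD$, and $\Phi(\cG)$ is coherent over $\cR$ by the graded Nakayama lemma. Finally, $\gr M(\cG)$ is a quotient of $\Phi(\cG)/\hbar$.
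\end{proof}

A section $\sigma\in H^0(\bS^*,\cA)_j$ with $j\geq0$ induces a $\cD$-linear map $M(\cG\otimes\cA^{-1})\to M(\cG)$ which raises the filtration by at most $j$.

\subsection{Classes supported on the opers}\label{gysinsec}
Let $U$ be a symplectic vector space of dimension $2n$. A Lagrangian subspace $L$, with annihilator $L^\perp\subset U^*$, defines a line
\[
\det L^\perp\otimes\det L\ \subset\ {\textstyle\bigwedge^n}U^*\otimes{\textstyle\bigwedge^n}U.
\]
The symplectic form identifies this line with $(\det L)^{\otimes2}$. These lines span the irreducible representation of ${\rm Sp}_{2n}$ with highest weight $2\varpi_n$. Let $N$ be its dimension.

Applied to the relative tangent spaces of $\bU$, this construction gives a vector bundle of rank $N$. We extend it to $\bS$ by letting
\begin{equation}\label{Eeq}
\cE\ \subset\ \Omega^n_{\bS/\A^1}\otimes\mathcal Hom(\Omega^n_{\bS/\A^1},\OO_\bS)
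\end{equation}
be the subsheaf of sections which lie in this bundle over $\bU$.

Let $t_1,\dots,t_n$ be local equations of $\bOp$, and put $\tau=\partial_{b_1}\wedge\dots\wedge\partial_{b_n}$. Since the opers are Lagrangian, $(dt_1\wedge\dots\wedge dt_n)\otimes\tau$ is a section of $\cE|_\bOp$. For a section $e$ of $\cP|_{\bOp\times Y}$, the generalized fraction
\[
\begin{bmatrix}(dt_1\wedge\dots\wedge dt_n)\otimes\tau\otimes e\\ t_1,\dots,t_n\end{bmatrix}
\]
does not depend on the $t_i$. It defines a class in the $n$th local cohomology of $\cE\otimes\cP$ along $\bOp\times Y$. Let $\gamma(e)$ be its image in $R^n\pr_*(\cE\otimes\cP)$. The map $\gamma$ is $\cR$-linear.

Fix a nonzero polynomial $f$ on $\Op$. Put $M=M(\cE)$. Let $M'\subset M$ be the $\cD$-submodule consisting of the classes $\gamma(fe)$, where $e$ is a section of $\pr_*(\cP|_{\Op\times Y^\circ})$.

\begin{thm}\label{genthm}
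There exist $s\geq0$ and a nonzero $\sigma\in H^0(S,\cA^s)$ such that
\[
\sigma\cdot M(\cE\otimes\cA^{-s})\subset M'
\]
at the generic point of $Y$.
\end{thm}

\subsection{Monodromy of the spectral curves}
The following lemma is the only place where the proof needs $n\geq2$. For $r=0$ much more precise results are known (\cite{Baraglia}).

\begin{lem}\label{monlem}
The monodromy group of the anti-invariant cohomology $H^1(\Sigma_q,\mathbb C)^-$, for $q\in B^\circ(\mathbb C)$, is Zariski dense in ${\rm Sp}_{2n}$.
\end{lem}

\begin{proof}
The bundle $\omega^2(-D)$ has degree $\delta=4g-4+r$. It is very ample unless $(g,r)$ is $(2,0)$ or $(1,2)$. In these two cases, let $X\to\PP^1$ be the double cover given by $\Omega_X$, resp.\ by $\OO(D)$. Pullback identifies $B$ with the space $B$ of a curve of type $(0,6)$, resp.\ $(0,5)$, and it identifies the two local systems on a dense open set. So we may assume that $\omega^2(-D)$ is very ample.

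Choose a general pencil $q_t=q_1-tq_0$ in $B$, and put $\varphi=q_1/q_0:X\to\PP^1$. The map $\varphi$ is simply branched. Its branch values, the values $\varphi(x_i)$ and $\infty$ are pairwise distinct. Let $\mathbb L$ be the rank one local system defined by the double cover $\Sigma_{q_0}\to X$.

The monodromy group $G$ of $\varphi_*\mathbb L$ consists of signed permutation matrices of size $\delta$. The local monodromy is a signed transposition at a branch value, a single change of sign at $\varphi(x_i)$, and $-1$ at $\infty$. Hence $G$ is generated by reflections and contains $-1$. As $X$ is connected, we may change the signs of the basis vectors $e_i$ so that $G$ contains the symmetric group. Since $-1\in G$, the group also contains a reflection with root $e_i$ or $e_i+e_j$. If $\delta\leq2$, then $r>0$ and a root $e_i$ occurs. In all cases it follows that $\varphi_*\mathbb L$ is irreducible.

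The local system $t\mapsto H^1(\Sigma_{q_t})^-$ is the middle convolution of $\varphi_*\mathbb L$ with the quadratic character. It is therefore irreducible (\cite[\S\S 2.9, 3.3]{Katz}). At each finite singular value of $t$ the curve $\Sigma_{q_t}$ acquires one node, so its monodromy group is generated by symplectic transvections. The Lie algebra generated by their logarithms acts irreducibly, and hence equals $\mathfrak{sp}_{2n}$ by \cite[Lemme 5.11]{Deligne}.
\end{proof}

\subsection{Smooth spectral curves}\label{smoothsec}
In this subsection we work over $B^\circ$ and $Y^\circ$. A point of $Z^\circ$ is a pair $(q,\tilde y)$ with $\tilde y\in\Sigma_q^m$. The sheaf $\cP/\hbar\cP$ is the direct image of a line bundle $\cL$ on $\bS_0\times_BZ^\circ$. The fiber of $\cL$ at a spectral line bundle $\mathcal N$ and a point $\tilde y$ is $\bigotimes_i\mathcal N_{\tilde y_i}$.

On each fiber of $h$ the bundle $\cL$ is algebraically trivial. It is classified by a map from $\Sigma_q^m$ to the dual Prym variety, which up to isogeny and translation is the Abel--Prym map. The codifferential of this map evaluates the Prym differentials $q'/\sqrt q$, for $q'\in B$, at the points $\tilde y_i$. By the definition of $Y^\circ$ it is injective, so the map is smooth.

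Let $C\subset Z^\circ$ be the preimage of the zero section. It is smooth over $B^\circ$ and has pure dimension $m$. Mumford's computation of the cohomology of the Poincar\'e bundle (\cite[\S 13]{Mumford}) gives
\begin{equation}\label{mumeq}
R^ih_*\cL=0\quad(i\neq n),\qquad R^nh_*\cL\ \text{ is a line bundle on }C.
\end{equation}

At a general point of any component of $C$, no $\tilde y_i$ is a ramification point of $\Sigma_q\to X$. Otherwise the Abel--Prym map on $\Sigma_q^{m-1}$ would have a fiber of dimension $m-n$. The map would be nowhere smooth along that fiber. But its non-smooth locus has dimension $\leq n-1<m-n$.

\begin{prop}\label{smoothprop}
Over $B^\circ$, the characteristic variety $\Ch(M/M')$ is contained in $C$ and contains no component of $C$.
\end{prop}

\begin{proof}
Over $B^\circ$ the tangent bundle of $\bS_0$ is an extension of $h^*T_B$ by the Lagrangian subbundle $h^*\Omega_B$. So $\cE|_{\bS_0}$ has a filtration whose quotients are pulled back from $B^\circ$. By Lemma \ref{goodlem} and (\ref{mumeq}), $\Ch(M)$ is contained in $C$ over $B^\circ$, and each component $C_1$ of $C$ has multiplicity at most $N$ in $M$. Multiplicities are additive. It therefore suffices to show that $C_1$ has multiplicity at least $N$ in $M'$.

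Choose a point $c=(q_0,\tilde y)\in C_1$, with image $y\in Y^\circ$, such that no $\tilde y_i$ is a ramification point and the top degree part of $f$ does not vanish at $q_0$. Put $P=h^{-1}(q_0)$ and $\hat\OO=\hat\OO_{C,c}$. Let $\mathfrak S$ be the formal completion of $\bS$ along $P$, and $\mathfrak X$ that of $\bS\times Y$ along $P\times\{y\}$. Let $\Sigma^\circ$ be the complement of the ramification points in $\Sigma_{q_0}$.

\medskip\noindent{\sl Step 1: the formal splitting.}
Over $\Sigma^\circ\times P$ the bundle $E$ is the sum of the two eigenlines of $\theta$. This lifts uniquely to a $\nabla$-stable splitting over $\Sigma^\circ\times\mathfrak S$. Indeed, $\hbar$ is nilpotent on each infinitesimal neighborhood of $P$, and ${\rm ad}\,\theta$ is invertible on off-diagonal matrices, so the splitting lifts by successive approximation. Let $\Psi$ be the horizontal section of $\End^0E$ which acts by $+1$ on the summand with the tautological eigenvalue and by $-1$ on the other.

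The tensor product of the $+1$ summands near $\tilde y_1,\dots,\tilde y_m$ is a direct summand $\hat\cL$ of $\cP|_{\mathfrak X}$. It is stable under $\cR$ and lifts $\cL$. Put $G=H^n(\mathfrak X,\hat\cL)$. By (\ref{mumeq}) and the theorem on formal functions, $H^{n-1}(\hat\cL/\hbar)=0$ and $H^n(\hat\cL/\hbar)\simeq\hat\OO$. Also $H^{n+1}(\mathfrak X,\hat\cL)=0$, because $\dim P=n$. Hence $G$ is an $\cR$-module without $\hbar$-torsion, and $G/\hbar G\simeq\hat\OO$.

\medskip\noindent{\sl Step 2: periods.}
Pairing with $\Psi$ maps the de Rham complex of $\End^0E$ to the complex $\hbar d:\OO\to\Omega^1$ on the affine curve $\Sigma^\circ$. Passing to cohomology gives an $\OO_{\mathfrak S}$-linear map
\[
T_{\bS/\A^1}|_{\mathfrak S}\to\OO_{\mathfrak S}\otimes H,\qquad H=H^1_{\rm dR}(\Sigma^\circ).
\]
Using the symplectic form we obtain $\cE|_{\mathfrak S}\to\OO_{\mathfrak S}\otimes W$, where $W=(\bigwedge^nH)^{\otimes2}$. Together with the projection to $\hat\cL$, this defines an $\cR$-linear map
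\[
\mu:\Phi(\cE)\to G\otimes W
\]
on an affine neighborhood of $y$.

On the Hitchin section we have $\Psi=\theta/\sqrt q$, with $\sqrt q$ expanded around $q_0$. There the tangent vector $q'\in B$ is sent to the class of $q'/\sqrt q$, up to a constant. So $\tau$ is sent to a constant multiple of
\[
\Pi(q)=[q'_1/\sqrt q]\wedge\dots\wedge[q'_n/\sqrt q],
\]
where $q'_1,\dots,q'_n$ is a basis of $B$. This is the Taylor expansion, in a flat frame, of a generator of the determinant of the Hodge subspace of $H^1(\Sigma_q)^-$.

Let $W'\subset W$ be the span of the Taylor coefficients of $\Pi\otimes\Pi$. By analytic continuation, $W'\otimes\mathbb C$ is stable under monodromy. It contains the square of the determinant of a Lagrangian subspace. Lemma \ref{monlem} therefore gives $\dim W'\geq N$.

Homogenize $f$ to a function on $\bOp$. Choose a homogeneous section $e$ of $\cP|_{\bOp\times Y}$ near $y$, of large weight, whose component in $\cL$ at $(q_0,y)$ is nonzero. Put $v=\gamma(fe)\in\Phi(\cE)$. The bundle $\cL$ is trivial on the fiber $P$ over $c$, and the class of a point is nonzero in $H^n(P,\OO_P)$ by Serre duality. Since $\bOp$ meets $P$ transversally in one point, we get
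\begin{equation}\label{symboleq}
\mu(v)\equiv u\cdot(\Pi\otimes\Pi)\pmod\hbar
\end{equation}
for some generator $u$ of the $\hat\OO$-module $G/\hbar G$.

\medskip\noindent{\sl Step 3: differentiation along $C_1$.}
Let $a\in\cR$ be a homogeneous element whose symbol vanishes on $C_1$. Then $aG\subset\hbar G$, so $\nabla_a=\hbar^{-1}a$ acts on $G$. On $G/\hbar G$ it satisfies $[\nabla_a,\phi]=\{a,\phi\}$ for all functions $\phi$ on $T$.

Taking $\phi$ in the ideal of $C_1$, we see that the Hamiltonian vector fields $\{a,\cdot\}$ are tangent to $C_1$. They span its tangent space at $c$, because $T$ is symplectic at $c$ and $\dim T=2\dim C_1$. On $G/\hbar G=\hat\OO u$ the operator $\nabla_a$ is the vector field $\{a,\cdot\}$ plus multiplication by an element of $\hat\OO$.

Recall that $C_1\to B^\circ$ is smooth. By (\ref{symboleq}), the reductions of the elements $\nabla_{a_1}\cdots\nabla_{a_k}\mu(v)$ thus span the same $\hat\OO$-module as all derivatives of $\Pi\otimes\Pi$. This module is $\hat\OO u\otimes W'$.

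Choose finitely many elements $\hbar^{-k}a_1\cdots a_kv$, including $v$, whose images span this module. They generate a graded $\cR$-submodule of $\Phi(\cE)[\hbar^{-1}]$. It is the Rees module of a good filtration on $\cD v\subset M'$, and $\mu$ sends it into $G\otimes W$. Reducing modulo $\hbar$ gives an $\OO_T$-linear map $\gr(\cD v)\to\hat\OO\otimes W$ whose image has rank at least $N$ over $\OO_{C_1}$. So $C_1$ has multiplicity at least $N$ in $M'$.
\end{proof}

\subsection{Singular spectral curves}
A coherent $\cD$-module is {\sl pure of dimension $\ell$} if the characteristic variety of every nonzero coherent submodule has dimension $\ell$. The next lemma is a form of the purity theorem of Gabber and Kashiwara.

\begin{lem}\label{purelem}
A coherent $\cD$-module $Q$ on $Y^\circ$ which is pure of dimension $\ell$ has a good filtration such that all associated subvarieties of $\gr Q$ have dimension $\ell$.
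\end{lem}

\begin{proof}
Put $c=2m-\ell$. Since $\gr\cD$ is regular of dimension $2m$, the ring $\cD$ is Auslander regular. Hence $Q^*=\mathcal Ext^c(Q,\cD)$ has dimension $\leq\ell$, and $Q$ embeds into $\mathcal Ext^c(Q^*,\cD)$ (\cite[Appendix IV]{Bjork}).

Let $\mathbf Q^*$ be the Rees module of a good filtration on $Q^*$. The sheaves $\mathcal Ext^i(\gr Q^*,\gr\cD)$ vanish for $i<c$, and for $i=c$ all their associated subvarieties have codimension $c$. Apply $\mathcal Ext_\cR(\mathbf Q^*,-)$ to $0\to\cR\to\cR\to\gr\cD\to0$. We find that $\mathcal Ext^c_\cR(\mathbf Q^*,\cR)$ has no $\hbar$-torsion, and that its reduction modulo $\hbar$ embeds into $\mathcal Ext^c(\gr Q^*,\gr\cD)$. It is therefore the Rees module of a good filtration on $\mathcal Ext^c(Q^*,\cD)$ with the required property. Take the induced filtration on $Q$.
\end{proof}

\begin{prop}\label{singprop}
Let $Q$ be pure of dimension $\ell\geq m$, and suppose that $\Ch(Q)$ is contained in the part of $Z^\circ$ over $B\setminus B^\circ$. For every $\cG$ and every $\cD$-linear map $\alpha:M(\cG)\to Q$ there is a nonzero $\sigma\in H^0(S,\cA)$ such that $\alpha\circ\sigma=0$ on $M(\cG\otimes\cA^{-1})$.
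\end{prop}

\begin{proof}
Filter $Q$ as in Lemma \ref{purelem}, and put $M_1=M(\cG\otimes\cA^{-1})$. The sheaf $\mathcal H=\mathcal Hom(\gr M_1,\gr Q)$ is a coherent $\OO_{Z^\circ}$-module by Lemma \ref{goodlem}. Its associated subvarieties have dimension $\geq m$. By (\ref{badeq}), their closures in $Z$ meet $Z\setminus Z^\circ$ in codimension at least two. Hence the direct image of $\mathcal H$ on $Z$ is coherent (\cite[5.11.4]{EGA}).

Since $Z\to B$ is proper, $H^0(Z^\circ,\mathcal H)$ is a finitely generated graded $\OO(B)$-module. It is supported on $B\setminus B^\circ$. Its part of degree $j$ therefore vanishes for $j\ll0$ and has dimension $O(j^{n-2})$ for $j\to\infty$.

Let ${\rm Hom}_j$ be the space of $\cD$-linear maps $M_1\to Q$ which raise the filtration by at most $j$. Then ${\rm Hom}_j/{\rm Hom}_{j-1}$ embeds into $H^0(Z^\circ,\mathcal H)_j$, and $\bigcap_j{\rm Hom}_j=0$. It follows that $\dim{\rm Hom}_j=O(j^{n-1})$.

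The map $\alpha$ raises the filtration by at most some $j_0$. So $\sigma\mapsto\alpha\circ\sigma$ is a linear map $H^0(\bS^*,\cA)_j\to{\rm Hom}_{j+j_0}$. By Lemma \ref{amplelem}.(a), it has a nonzero kernel for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genthm}]
Let $Q$ be the quotient of $M/M'$ by its $\OO_Y$-torsion. Every nonzero submodule of $Q$ has support $Y^\circ$, and so has dimension $\geq m$. The filtration by dimension $0=Q_0\subset\dots\subset Q_s=Q$ thus has pure quotients of dimension $\geq m$.

By Lemma \ref{purelem}, all components of $\Ch(Q_i/Q_{i-1})$ have dimension $\geq m$. Since $C$ has pure dimension $m$, Proposition \ref{smoothprop} shows that they all lie over $B\setminus B^\circ$.

Apply Proposition \ref{singprop} to $M\to Q_s/Q_{s-1}$. We get a section $\sigma_1$ such that $\sigma_1M(\cE\otimes\cA^{-1})$ maps into $Q_{s-1}$. Apply it next to $M(\cE\otimes\cA^{-1})\to Q_{s-1}/Q_{s-2}$, and so on. The product $\sigma=\sigma_1\cdots\sigma_s$ is nonzero because $S$ is integral, and $\sigma M(\cE\otimes\cA^{-s})$ maps to zero in $Q$.
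\end{proof}

\section{The admissible component}\label{admsec}
We now reduce the preceding constructions modulo $p$. We then construct the variety $\Lb$ and compute the integral over $\Lb$ of a class supported on $\Op$.

\subsection{Reduction modulo $p$}\label{redsec}
Choose a finitely generated subring $R\subset K$ over which $X$, $D$, $\vartheta$, $f$, the section $\sigma$ of Theorem \ref{genthm}, and all the varieties, sheaves and maps above are defined. To {\sl shrink} $R$ means to invert a nonzero element. The letter $k$ denotes an algebraic closure of the residue field at a closed point of $\Spec R$, and $p$ is its characteristic.

After shrinking $R$, we may assume the following for every $k$. We have $p\geq5$. The fibers $\bS_k$ and $S_k$ are normal and integral, and $\bS_k$ is finite over the moduli space of $X_k$, with $\bU_k$ as a dense open subset. The section $\sigma$ is nonzero on $S_k$, and Lemma \ref{amplelem}.(b) holds on $\bar S_k$. Over $\bU_k$ the bundle $\cE$ contains the lines attached to all Lagrangian subspaces.

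By (M4), the map $V:S_k\to B'$ is proper. Its fibers have dimension $\leq n$. This follows from (M2) by semicontinuity, since $\Gm$ contracts $B'\times\A^1$ to the origin.

\begin{lem}\label{cdlem}
For every quasi-coherent sheaf $\cG$ on $S_R$ we have $H^i(S_R,\cG)=0$ for $i>n$.
\end{lem}

\begin{proof}
We use descending induction on $i$, and may assume that $\cG$ is coherent. Extend $\cG$ to an equivariant coherent sheaf on $\bS_R$ without $\hbar$-torsion. By (\ref{leseq}), (\ref{largeeq}) and (M2), multiplication by $\hbar$ is surjective on $H^i(\bS^*_R,\cG)_j$ for $j\gg0$. So $H^i(S_R,\cG)$ is a finite $R$-module.

By induction $H^i$ is right exact, and hence $H^i(S_R,\cG)\otimes k=H^i(S_k,\cG_k)$. This group vanishes, since $S_k$ is proper over an affine space with fibers of dimension $\leq n$. Now apply Nakayama's lemma.
\end{proof}

\begin{prop}\label{specprop}
After shrinking $R$, there is for every $k$ a point $y\in Y(k)$ such that
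\[
\sigma\cdot H^n(S_k,\cE\otimes\cA^{-s}\otimes\cP_y)\ \subset\ \gamma\big(f\cdot H^0(\Op_k,\cP_y)\big).
\]
\end{prop}

\begin{proof}
Lemma \ref{goodlem} holds over $R$ with the same proof, where $\cD$ is the enveloping algebra of the logarithmic vector fields. So on a nonempty affine open set $Y_1\subset Y^\circ_R$, the module $M(\cE\otimes\cA^{-s})$ has finitely many generators over $\cD$. By Theorem \ref{genthm}, after shrinking $Y_1$ and $R$, their products with $\sigma$ lie in $M'$. As $M'$ is a $\cD$-submodule, the inclusion of Theorem \ref{genthm} holds over $Y_1$.

Shrink $R$ so that all fibers of $Y_1$ are nonempty, and take any $y\in Y_1(k)$. By Lemma \ref{cdlem}, the functor $H^n$ is right exact on $S_R\times Y_1$, and so commutes with specialization to $y$. The map $\gamma$ also commutes with specialization.
\end{proof}

\subsection{Construction of the component}
We work over $k$, and lift $(X,D)$ to $W_2(k)$. This defines the logarithmic inverse Cartier transform $C^{-1}$ (\cite{OV}, \cite{Schepler}; for the description used here see \cite{LSZ}, \cite{LSYZ}). It is a fully faithful functor, which takes a Higgs bundle $(\cV,\theta)$ on $X'$ with $\theta^{p-1}=0$ to a connection on $X$, and it works in families. Locally $C^{-1}(\cV,\theta)$ is $F^*\cV$, with the canonical connection modified by $F^*\theta$. The local pieces are glued by exponentials of multiples of $F^*\theta$. The $p$-curvature is $F^*\theta$ up to sign, and the residues are those of $\theta$. Put
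\[
\kappa(\cV,\theta)=C^{-1}(\cV,\theta)\otimes\OO\big(\tfrac{p-1}2D\big),
\]
where the last factor has the connection $d$. If $(\cV,\theta)$ is as in Definition \ref{conndef} with $\hbar=0$, then $\kappa(\cV,\theta)$ satisfies that definition with $\hbar=1$.

Suppose that $\theta^2=0$. Then $\kappa$ preserves stability and semistability. Indeed, if $\theta\neq0$, the only horizontal line subbundle is the one coming from $\ker\theta$. If $\theta=0$, the horizontal subbundles come from subbundles of $\cV$ by Cartier descent.

The $n$-dimensional vector space $\Lambda=H^1(X',\omega'^{-1})$ parameterizes extensions
\[
0\to\vartheta'^{-1}(-D')\to\cV_\lambda\to\vartheta'\to0.
\]
We give $\cV_\lambda$ the Higgs field $\cV_\lambda\to\vartheta'=\vartheta'^{-1}(-D')\otimes\omega'\to\cV_\lambda\otimes\omega'$. These Higgs bundles are stable. An isomorphism between two of them acts by the same scalar on the subbundle and on the quotient. So they are pairwise non-isomorphic, also over $k[\epsilon]/(\epsilon^2)$.

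Thus $\lambda\mapsto E_\lambda=\kappa(\cV_\lambda)$ maps $\Lambda$ to $\bU_k\cap V^{-1}(0)\subset S_k$, injectively on points and on tangent vectors. The $E_\lambda$ have nowhere vanishing $p$-curvature; in Mochizuki's terminology they are admissible. Each has a horizontal quotient
\[
w_\lambda:E_\lambda\to L:=(F^*\vartheta')\big(\tfrac{p-1}2D\big).
\]
Let $\Lb$ be the closure of $\Lambda$ in $S_k$, and $\Lt$ its normalization. They are projective, since $V$ is proper.

\begin{prop}\label{lambdaprop}
\begin{itemize}
\item[(a)] The map $V$ is smooth at the general point of $\Lambda$. In particular, $\Lb$ is an irreducible component of $V^{-1}(0)$.
\item[(b)] We have $(\cA^n\cdot\Lb)\geq p^n$.
\item[(c)] For $y\in Y(k)$, the maps $w_\lambda^{\otimes m}$ extend to a nonzero map $w:\cP_y|_{\Lt}\to\OO_{\Lt}$, after a choice of basis of $\bigotimes_iL_{y_i}$.
\end{itemize}
\end{prop}

\begin{proof}
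(a) The bundle $\cV_0$ is split. For $q'\in B'$, deform its Higgs field over $k[\epsilon]/(\epsilon^2)$ by placing $\epsilon q'$ in the opposite corner. The new Higgs field satisfies $\theta^4=0$, so $\kappa$ applies. The result is a tangent vector to $S_k$ at $E_0$ on which $dV$ takes the value $\pm q'$. Hence $dV$ is surjective at $E_0$, and therefore on a dense open subset of $\Lambda$.

(b) The functor $\kappa$ induces a morphism on the projective moduli space of semistable Higgs bundles on $X'$ with $\theta^2=0$. Let $\cA'$ be the ample bundle of (M1) on that space. By semistable reduction, every curve in this space carries a family $(\cV,\theta)$ after a finite cover. The bundles $C^{-1}(\cV,t\theta)$, for $t\in\A^1$, deform $C^{-1}(\cV,\theta)$ to $F^*\cV$. Since $F$ has degree $p$, the functor $\kappa$ multiplies $c_2(\End\cV)$ by $p$. By (M1), $\kappa^*\cA$ is numerically equivalent to $\cA'^{\,p}$.

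Let $\Lb'$ be the closure of $\Lambda$ among the Higgs bundles. Then $\kappa$ induces a finite birational map from the normalization of $\Lb'$ to $\Lb$. So $(\cA^n\cdot\Lb)=p^n(\cA'^{\,n}\cdot\Lb')\geq p^n$.

(c) We have $L^2=F^*\omega'\otimes\det E_\lambda$. Under this identification the $p$-curvature of $E_\lambda$ is $w_\lambda\otimes w_\lambda$, up to a nonzero constant. Consider the local ring of $\Lt$ at a point of codimension one. Over a finite extension of this ring, the generic $E_\lambda$ has a semistable model. The $p$-curvature of the model is integral, hence so is $w_\lambda$. Local sections of $\cP_y$ give integral sections of $\bigotimes_iE_{y_i}$. Their images under $w_\lambda^{\otimes m}$ are therefore regular in codimension one, and so regular on the normal variety $\Lt$. The map $w$ is nonzero because $w_\lambda$ is surjective.
\end{proof}

\begin{lem}\label{bezoutlem}
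After shrinking $R$, the section $\sigma$ does not vanish identically on $\Lb$, for any $k$.
\end{lem}

\begin{proof}
We measure degrees on $\bar S_k$ with respect to $\Theta$. The closure of the divisor of $\sigma$ has degree at most some $d_0$ independent of $k$. Suppose that one of its components $Z_1$ contains $\Lb$. It has dimension $2n-1$.

Given an irreducible $Z_i\supset\Lb$ of dimension $>n$, Proposition \ref{lambdaprop}.(a) shows that some $V_j$ does not vanish on $Z_i$. By (M4), $V_j$ is a section of $\OO(p\Delta)$. Let $Z_{i+1}$ be a component of its divisor on $Z_i$ which contains $\Lb$. Since $\Theta(-\Delta)$ is ample, $\deg Z_{i+1}\leq p\deg Z_i$.

After $n-1$ steps we reach $Z_n=\Lb$. Proposition \ref{lambdaprop}.(b) gives $p^n\leq d_0p^{n-1}$. It thus suffices to invert the primes $p\leq d_0$.
\end{proof}

\subsection{A residue formula}
Let $K_{\Lt}$ be the dualizing sheaf of $\Lt$. An $n$-form on $S_k$ pulls back to a section of $K_{\Lt}$, as $\Lt$ is normal. Using (\ref{Eeq}), we define
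\[
\rho:(\cE\otimes\cP_y)|_{\Lt}\to K_{\Lt},\qquad
\alpha\otimes\beta\otimes e\mapsto\beta(dV_1\wedge\dots\wedge dV_n)\;w(e)\;\alpha|_{\Lt}.
\]
Composing with the trace $H^n(\Lt,K_{\Lt})\to k$ gives a functional
\[
I:H^n(S_k,\cE\otimes\cP_y)\to k.
\]
The variety $\Op_k$ is affine and closed in $S_k$, so only finitely many points of $\Lt$ lie over it. For such a point $z$, let $m_z$ be the multiplicity of the ideal $(t_1,\dots,t_n)$ in $\OO_{\Lt,z}$.

\begin{prop}\label{resprop}
\begin{itemize}
\item[(a)] The map $\rho$ is nonzero.
\item[(b)] For $e\in H^0(\Op_k,\cP_y)$ we have, up to a universal sign,
\[
I(\gamma(e))=\sum_{z}m_z\,J(z)\,w(e)(z),
\]
where $z$ runs over the points of $\Lt$ above $\Op_k$.
\end{itemize}
\end{prop}

\begin{proof}
(a) At a general point $z\in\Lambda$ we have $T_z\Lambda=\ker dV$, by Proposition \ref{lambdaprop}.(a). Choose a Lagrangian complement $L_z$ to $T_z\Lambda$, and a generator $\alpha\otimes\beta$ of $\det L_z^\perp\otimes\det L_z\subset\cE_z$. Then $\alpha$ is nonzero on $T_z\Lambda$ and $\beta(dV_1\wedge\dots\wedge dV_n)\neq0$. Combine this with Proposition \ref{lambdaprop}.(c).

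(b) The class $\gamma(e)$ is supported on $\Op_k$, so $I(\gamma(e))$ is a sum of local residues. On $\Op_k$ we have $\tau(dV_1\wedge\dots\wedge dV_n)=J$. The contribution of $z$ is therefore
\[
\Res_z\begin{bmatrix}\phi\;dt_1\wedge\dots\wedge dt_n\\ t_1,\dots,t_n\end{bmatrix},
\]
where $\phi\in\OO_{\Lt,z}$ satisfies $\phi(z)=J(z)\,w(e)(z)$. The completed local ring at $z$ is finite of generic degree $m_z$ over $k[[t_1,\dots,t_n]]$. Residues are compatible with traces, so the contribution equals ${\rm Tr}(\phi)(0)=m_z\phi(z)$.
\end{proof}

\section{Hyperbolic ordinariness}\label{mainsec}
We combine the results of \S\ref{admsec} to prove the main theorem, and then draw some consequences.

\subsection{The main theorem}

\begin{thm}\label{mainthm}
Fix $(g,r)$ with $3g-3+r\geq2$ and an integer $d\geq0$. There is a constant $p_0=p_0(g,r,d)$ with the following property. Let $X$ be a smooth $r$-pointed curve of genus $g$ over an algebraically closed field of characteristic $p\geq p_0$, and let $f$ be a nonzero polynomial of degree $\leq d$ on $\Op$. Then there is an ordinary nilpotent $z\in\Op$ with $f(z)\neq0$. In particular, $X$ is hyperbolically ordinary.
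\end{thm}

\begin{proof}
Call a pair $(X,f)$ {\sl good} if such a point $z$ exists. We first start with a pair $(X,f)$ over $K$, and choose $R$ as in \S\ref{redsec}, shrunk as in Proposition \ref{specprop} and Lemma \ref{bezoutlem}. We claim that $(X_k,f)$ is good for every $k$.

Suppose that it is not. Since $V$ vanishes on $\Lb$, the function $fJ$ then vanishes at every point of $\Op_k\cap\Lb$. Take $y$ as in Proposition \ref{specprop}. By Proposition \ref{resprop}.(b), the functional $I$ kills $\gamma(f\cdot H^0(\Op_k,\cP_y))$. By Proposition \ref{specprop}, it follows that $I\circ\sigma=0$ on $H^n(S_k,\cG)$, where $\cG=\cE\otimes\cA^{-s}\otimes\cP_y$.

On the other hand, $\rho\circ\sigma$ is nonzero by Proposition \ref{resprop}.(a) and Lemma \ref{bezoutlem}. Since $\Lt\to\Lb$ is birational, it induces a nonzero map from $\cG|_{\Lb}$ to the dualizing sheaf of $\Lb$. By Serre duality this gives a nonzero functional on $H^n(\Lb,\cG|_{\Lb})$. The restriction map $H^n(S_k,\cG)\to H^n(\Lb,\cG|_{\Lb})$ is surjective by Lemma \ref{cdlem}. Hence $I\circ\sigma\neq0$. This contradiction proves the claim.

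It remains to make the bound uniform. Choose a scheme $\mathcal T$ of finite type over $\mathbb Z[1/2]$, carrying a family of pairs $(X,f)$ with $f\neq0$ and $\deg f\leq d$, in which every such pair over an algebraically closed field of odd characteristic occurs. Let $\mathcal T_1\subset\mathcal T$ be an integral closed subscheme dominating $\Spec\mathbb Z$. Apply the claim to its geometric generic point. We find a dense open subset of $\mathcal T_1$ whose closed points are all good. An integral closed subscheme which does not dominate $\Spec\mathbb Z$ lies over a single prime. By noetherian induction, there is a $p_0$ such that all closed points of $\mathcal T$ of characteristic $p\geq p_0$ are good.

Finally, the good points form an open subset of $\mathcal T\otimes\mathbb F_p$, because $\mathcal N^{\rm ord}_{g,r}\to\mathcal M_{g,r}$ is \'etale. An open subset of $\mathcal T\otimes\mathbb F_p$ which contains all closed points is the whole scheme.
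\end{proof}

\subsection{Consequences}
Put $p_0=p_0(g,r,0)$. Mochizuki's theory of canonical liftings (\cite[Chapters III, IV]{M1}) applies to any curve with an ordinary nilpotent indigenous bundle. We therefore obtain the following.

\begin{cor}
Suppose that $3g-3+r\geq2$ and $p\geq p_0$.
\begin{itemize}
\item[(a)] The \'etale morphism $\mathcal N^{\rm ord}_{g,r}\to\mathcal M_{g,r}\otimes\mathbb F_p$ is surjective.
\item[(b)] Every smooth curve of type $(g,r)$ over an algebraically closed field $k$ of characteristic $p$ is the reduction of a canonical curve over $W(k)$. That is, it has a lift carrying an indigenous bundle with ordinary reduction which is invariant under the renormalized Frobenius pullback.
\item[(c)] A smooth curve of type $(g,r)$ over a number field has hyperbolically ordinary reduction at every prime of good reduction with residue characteristic at least $p_0$.
\end{itemize}
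\end{cor}

An ordinary nilpotent indigenous bundle has nowhere vanishing $p$-curvature (\cite[Chapter II, \S 3]{M1}). In the terminology of \cite{Bouw} it has strength zero, and then the minimal degree of a polynomial solution is $(r-2)(p-1)/2$. The correspondence of \cite{BW} and \cite[\S 2.2]{Bouw} thus gives a solution of the accessory parameter problem with prescribed singularities.

\begin{cor}
Let $r\geq5$ and $p\geq p_0(0,r,0)$, and let $x_1,\dots,x_r$ be any distinct points of $\PP^1_k$. There is a second order Fuchsian operator with these singularities, logarithmic local monodromy and nilpotent $p$-curvature which is a simple solution of the accessory parameter equations. The minimal degree of its polynomial solutions is $(r-2)(p-1)/2$. In particular, there is a deformation datum of signature $(0,\dots,0)$, without spikes, whose singularities are exactly $x_1,\dots,x_r$.
\end{cor}

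\begin{rem}
The size of $p$ enters when Theorem \ref{genthm} is spread out and in Lemma \ref{bezoutlem}. Neither step suggests a counterexample for small $p$, but the method says nothing about those primes.
\end{rem}

\end{document}
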